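# The two-weight inequality for Bergman projections and smooth singular integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the $L^2$ two-weight problem for the Bergman projection of the disc. For arbitrary weights, the projection is bounded if and only if Sarason's Berezin condition and the testing conditions on Carleson squares hold. The sufficiency extends to every projection induced by a radial weight in the doubling class $\mathcal D$. The same argument solves the two-weight problem for the Cauchy and Beurling transforms in the plane, for measures with no common atom. It also gives a polynomial testing theorem for all sufficiently smooth Calderón–Zygmund kernels on $\mathbb R^n$. No energy, doubling or support condition is imposed on the measures.

## 1. Introduction

Duan, Guo, Hong and Yan [5] study Toeplitz operators $P_\nu M_\phi$ with rough symbols $\phi$, where $P_\nu$ is the Bergman projection of a radial weight $\nu\in\mathcal D$. Behind such questions lies the *two-weight problem*: given a kernel $\mathcal K$, for which positive measures $\sigma,\omega$ is
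$$Tf(z)=\int\mathcal K(z,w)f(w)\,d\sigma(w)$$
bounded from $L^2(\sigma)$ to $L^2(\omega)$? For example, the boundedness of $P_\nu M_\phi:L^2(u\nu\,dA)\to L^2(v\nu\,dA)$ is the case $d\sigma=|\phi|^2u^{-1}\nu\,dA$, $d\omega=v\nu\,dA$.

Let $\mathcal N$ be the norm of $T$, and put $T^*g(w)=\int\overline{\mathcal K(z,w)}g(z)\,d\omega(z)$. Let $\mathcal T$ be the least constant in the *testing conditions*
$$\int_Q|T1_Q|^2d\omega\le\mathcal T^2\sigma(Q),\qquad \int_Q|T^*1_Q|^2d\sigma\le\mathcal T^2\omega(Q).$$
Here $Q$ runs over Carleson squares in the disc, or over cubes in $\mathbb R^n$. Trivially $\mathcal T\le\mathcal N$.

### Previous results

*Bergman projections.* The one-weight problem was solved by Békollé and Bonami [3]. Aleman, Pott and Reguera [1] solved the two-weight problem for the positive kernel $|1-z\bar w|^{-2}$, and for the projection itself when both densities are squared moduli of analytic functions. They also showed that Sarason's condition alone is insufficient. Other results require doubling-type assumptions (Fang and Wang [6]) or radial weights (Peláez and Rättyä [15]).

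*Singular integrals.* Nazarov, Treil and Volberg [14] initiated the testing approach. For the Hilbert transform it was completed by Lacey, Sawyer, Shen and Uriarte-Tuero and by Lacey [10], and Hytönen [8] included common atoms. These proofs use the monotonicity of the kernel. For other operators, the known theorems impose side conditions such as:

- energy conditions [18];
- doubling measures [2];
- one measure on a line or circle, for the Cauchy transform [11];
- one measure on a $C^{1,\mathrm{Dini}}$ curve, for Riesz transforms [12].

### New results

**Theorem 1.** Let $\sigma,\omega$ be finite positive Borel measures on $\mathbb D$.

**(a)** Let $\mathcal K(z,w)=(1-z\bar w)^{-s}$ with $s>1$. Then $\mathcal N\asymp\mathcal B+\mathcal T$, where
$$\mathcal B^2=\sup_{a\in\mathbb D}\int\frac{(1-|a|^2)^s}{|1-\bar aw|^{2s}}\,d\sigma(w)\int\frac{(1-|a|^2)^s}{|1-\bar az|^{2s}}\,d\omega(z).$$

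**(b)** Let $\mathcal K$ be the Bergman kernel of any $\nu\in\mathcal D$. Then $\mathcal N\lesssim\mathcal A+\mathcal T$, where $\mathcal A$ is the analogue (2.1) of $\mathcal B$, formed with $\lambda(t)=t\int_{1-t}^1\nu(r)\,dr$ for $t\le1$.

The classical Bergman projection is the case $s=2$.

On $\mathbb R^n$, fix $s>0$ and an integer $\kappa\ge5s+6$. Consider kernels with
$$|\nabla_z^j\mathcal K(z,w)|+|\nabla_w^j\mathcal K(z,w)|\lesssim|z-w|^{-s-j},\qquad0\le j\le\kappa.\tag{1.1}$$
Norms and testing constants now mean suprema over the truncations $\mathcal K1_{|z-w|\ge\varepsilon}$. Let $\mathcal T_\kappa$ be the least constant such that
$$\|1_IT(q1_I)\|_{L^2(\omega)}\le\mathcal T_\kappa\|q1_I\|_{L^2(\sigma)}$$
and the dual inequality hold for all cubes $I$ and all polynomials $q$ of degree less than $\kappa$. With $\ell$ the side length of $I$, put
$$A^2=\sup_I\frac{\sigma(I)\omega(I)}{\ell^{2s}},\qquad
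\mathcal A^2=\sup_I\int\frac{\ell^s\,d\sigma}{(\ell+\operatorname{dist}(\cdot,I))^{2s}}\int\frac{\ell^s\,d\omega}{(\ell+\operatorname{dist}(\cdot,I))^{2s}}.$$

**Theorem 2.** Let $\sigma,\omega$ be locally finite positive Borel measures on $\mathbb R^n$ with no common atom.

**(a)** Every kernel (1.1) satisfies $\mathcal T_\kappa\le\mathcal N\lesssim A+\mathcal T_\kappa$. For the vector Riesz kernels $(z-w)|z-w|^{-s-1}$ with $s\ge1$, we have $\mathcal N\asymp A+\mathcal T_\kappa$.

**(b)** If $n=1$, every kernel (1.1) satisfies $\mathcal N\lesssim\mathcal A+\mathcal T$.

**(c)** For the Cauchy and Beurling kernels $(z-w)^{-s}$ on $\mathbb C$, where $s=1,2$, we have $\mathcal N\asymp\mathcal A+\mathcal T$.

All these results concern $L^2$. We do not decide whether indicators alone suffice for general kernels when $n\ge2$. Nor do we characterize the bounded Toeplitz operators on the analytic subspace $A^2_\nu$.

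### Method

We use the random grids of [14], averaged as in [7], and the weighted Alpert projections of Rahm, Sawyer and Wick [17]. There are three new steps.

1. We pair *ordinary averages* of $f$ with *Alpert differences* of $g$ (Section 3). High-order cancellation controls the cubes where $\sigma$ is doubling with respect to all ancestors. On all other cubes the Muckenhoupt ratio decays geometrically. A related gain was used for positive operators in [9].
2. A finite-dimensional Carleson embedding then replaces averages by polynomial projections (Section 4).
3. In one real or complex variable, a polynomial has finitely many zeros. This reduces polynomial testing to indicator testing (Section 6).

## 2. A common framework

Each point $z\in X$ has a base point $x(z)$ and a height $y(z)>0$. There are two cases.

**(E)** $X=\mathbb R^n$, $x(z)=z$, and $y(z)=\varepsilon$ for a fixed $\varepsilon>0$. Cubes are half-open and axis-parallel. The measures are locally finite.

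**(D)** $X=\mathbb D$, $n=1$, and $z=(1-y)e^{2\pi ix}$ with $x\in\mathbb R/\mathbb Z$ and $x(0)=0$. Cubes are half-open arcs. A dilate of length at least 1 means the whole circle, of length 1. The measures are finite.

Define
$$Q_I=\{z:x(z)\in I,\ y(z)\le\ell(I)\},$$
$$d(z,w)=|x(z)-x(w)|+y(z)+y(w),\qquad d_I(w)=\ell(I)+\operatorname{dist}(x(w),I)+y(w).$$
In (D), the sets $Q_I$ are the Carleson squares and $d(z,w)\asymp|1-z\bar w|$.

From now on $1_I$, $\sigma(I)$ and $\omega(I)$ mean $1_{Q_I}$, $\sigma(Q_I)$ and $\omega(Q_I)$. We write $\langle f\rangle_I$ for the $\sigma$-average of $f$ over $Q_I$, taken to be 0 if $\sigma(I)=0$. Norms are those of $L^2(\sigma)$ or $L^2(\omega)$, as appropriate.

Let $\lambda$ be positive and nondecreasing, with
$$(t/u)^{s_0}\lesssim\lambda(t)/\lambda(u)\lesssim(t/u)^s\qquad(0<u\le t).$$
Here $s_0>0$, and $s_0>1$ in (D). Put
$$A^2=\sup_I\frac{\sigma(I)\omega(I)}{\lambda(\ell(I))^2},\qquad
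\mathcal A^2=\sup_I\lambda(\ell(I))^2\int\frac{d\sigma}{\lambda(d_I)^2}\int\frac{d\omega}{\lambda(d_I)^2}.\tag{2.1}$$
Then $A\lesssim\mathcal A$.

Fix an integer $\kappa\ge5s+6$. Let $V_\sigma,V_\omega$ be vector spaces of polynomials of degree less than $\kappa$, both containing the constants. We make two assumptions on the kernel.

**(K1)** $|\mathcal K(z,w)|\lesssim1/\lambda(d(z,w))$.

**(K2)** For $w\notin Q_{3I}$,
$$\inf_{c\in\mathbb C}\sup_{Q_I}|\mathcal K(\cdot,w)-c|\lesssim\frac{\ell(I)/d_I(w)}{\lambda(d_I(w))},\qquad
\inf_{q\in V_\omega}\sup_{Q_I}|\mathcal K(\cdot,w)-q|\lesssim\frac{(\ell(I)/d_I(w))^\kappa}{\lambda(d_I(w))}.$$
The same holds for $\overline{\mathcal K(w,\cdot)}$, with $V_\sigma$ in place of $V_\omega$.

Let $\mathcal T_V$ be the least constant such that, for all cubes $I$,
$$\|1_IT(q1_I)\|\le\mathcal T_V\|q1_I\|\quad(q\in V_\sigma),\qquad\|1_IT^*(q1_I)\|\le\mathcal T_V\|q1_I\|\quad(q\in V_\omega).$$
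The constant $\mathcal T$ is defined using only $q=1$.

**Theorem 3.**

**(a)** $\mathcal N\lesssim A+\mathcal T_V$ in (E), and $\mathcal N\lesssim\mathcal A+\mathcal T_V$ in (D).

**(b)** Suppose $X$ is $\mathbb R$, $\mathbb C$ or $\mathbb D$, and each of $V_\sigma,V_\omega$ consists of polynomials in $z$ alone or in $\bar z$ alone. Then $\mathcal T_V\lesssim\mathcal A+\mathcal T$.

Implied constants never depend on $\sigma$, $\omega$ or $\varepsilon$. In each proof we assume that the right side is finite. We begin with three lemmas.

**Lemma 4.** The operators $S_tu(z)=\lambda(t)^{-1}\int_{d(z,w)\le t}|u(w)|\,d\sigma(w)$ satisfy $\|S_tu\|\lesssim A\|u\|$. Moreover, put
$$\mathsf P(I,u)=\frac1{\lambda(\ell(I))}\int\Big(\frac{\ell(I)}{d_I}\Big)^{s+1}|u|\,d\sigma.$$
Then every family of disjoint cubes of equal size satisfies
$$\sum_I\omega(I)\mathsf P(I,u)^2\lesssim A^2\|u\|^2.\tag{2.2}$$

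*Proof.* Tile the base by equal cubes $I$ of side between $t$ and $2t$. In (D), use the whole circle if $t\ge1$. Then
$$S_tu\le\lambda(t)^{-1}\sum_I1_{3I}\int1_{3I}|u|\,d\sigma.$$
Cauchy–Schwarz and bounded overlap give the first claim. If $\ell(I)=t$, then $\mathsf P(I,u)\lesssim\sum_{m\ge0}2^{-m}S_{2^mt}u$ on $Q_I$. This gives (2.2). ∎

**Lemma 5.** Let $a$ be a base point and $\rho_a(z)=|x(z)-a|+y(z)$. The operator with kernel $1/\lambda(\rho_a(z)+\rho_a(w))$ has norm $\lesssim\mathcal A$.

*Proof.* By symmetry it suffices to consider the kernel $1_{\rho_a(w)\le\rho_a(z)}/\lambda(\rho_a(z))$. Muckenhoupt's weighted Hardy inequality ([13]; see [8] for general measures) bounds its squared norm by
$$C\sup_{t>0}\ \sigma\{\rho_a\le t\}\int_{\rho_a\ge t}\lambda(\rho_a)^{-2}\,d\omega.$$
Now use (2.1) for the cube of side $3t$ centred at $a$. ∎

The next lemma is a form of the Carleson embedding theorem of Culiuc and Treil [4]. We include a version of their proof. For $V=\mathbb C$ it is the usual dyadic Carleson embedding.

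**Lemma 6.** Let $V$ be a finite-dimensional space of polynomials. Let $a_K$ be nonnegative Hermitian forms on $V$, indexed by the dyadic subcubes of a fixed cube. Suppose that
$$\sum_{K\subseteq I}a_K(q)\le B\|q1_I\|^2$$
for all $q\in V$ and all such cubes $I$. Let $q_K$ be the orthogonal projection of $f\in L^2(\sigma)$ onto $V1_K$. Then $\sum_Ka_K(q_K)\le C_{\dim V}B\|f\|^2$.

*Proof.* We may assume that $B=1$ and that only finitely many $a_K$ are nonzero. The form $M_K=\sum_{L\subseteq K}a_L$ is represented on $V1_K\subset L^2(\sigma)$ by an operator $0\le\mathsf M_K\le1$. For $0<t\le1$, put
$$m_K=\min_{q\in V}\big(\|(f-q)1_K\|^2+tM_K(q)\big).$$
The minimizer is $q_K(t)=(1+t\mathsf M_K)^{-1}q_K$. Using it as a competitor on each child $K'$ gives
$$m_K\ge t\,a_K(q_K(t))+\sum_{K'}m_{K'}.$$
Hence $t\sum_Ka_K(q_K(t))\le\|f\|^2$.

By Cramer's rule, $p(t)=\det(1+t\mathsf M_K)^2a_K(q_K(t))$ is a nonnegative polynomial of degree at most $2\dim V$. Therefore
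$$a_K(q_K)=p(0)\lesssim\int_0^1t\,p(t)\,dt\lesssim\int_0^1t\,a_K(q_K(t))\,dt.$$
Sum over $K$. ∎

## 3. Averages against Alpert differences

Let $\mathscr G,\mathscr G'$ consist of the dyadic subcubes of two cubes $I_0,I_0'$ of the same side $\ell_0$. Their $k$th generations $\mathscr G_k,\mathscr G'_k$ have side $\ell_k=2^{-k}\ell_0$. We write $K^{(m)}$ for the $m$th ancestor of $K$.

Let $f\in L^2(\sigma)$ be supported in $Q_{I_0}$. Define $E_kf$ to equal $f$ on $\{y>\ell_k\}$. On each $Q_I$ with $I\in\mathscr G_k$, let it equal the orthogonal projection of $f$ onto $V_\sigma1_I$. Define $H_k$ in the same way, with the constants in place of $V_\sigma$. Both are increasing sequences of orthogonal projections. They converge strongly to the identity because $y>0$. Put $D_k=E_{k+1}-E_k$.

Define $E'_k,D'_k$ similarly from $\mathscr G'$, $\omega$ and $V_\omega$. For $J\in\mathscr G'_k$ put $\Delta_J=1_JD'_k$. These are mutually orthogonal projections, $\Delta_J=\Delta_J1_J$, and $\Delta_J$ annihilates $V_\omega$.

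Fix an integer $r\ge4$, to be chosen in Section 5. For $k\ge0$, call $J\in\mathscr G'_{k+r}$ *good* if, for every $0\le j\le k$, it lies in some $I\in\mathscr G_j$ with
$$\operatorname{dist}(J,\partial I)\ge\sqrt{\ell(J)\ell(I)}.$$
For $K\in\mathscr G_k$, let $\Pi_K$ be the sum of the $\Delta_J$ over good $J\in\mathscr G'_{k+r}$ with $J\subset K$. By orthogonality,
$$\sum_{K\subseteq I}\|\Pi_KF\|^2\le\|1_IF\|^2.\tag{3.1}$$

Let $J$ occur in $\Pi_K$, let $I=K^{(m)}$, and put $\eta=(\ell(J)/\ell(I))^{1/2}\le2^{-m/2}$. If $w\notin Q_I$, then $w\notin Q_{3J}$ and $d_J(w)\ge\eta\,d_I(w)/2$. So (K2) gives
$$\|\Pi_K\mathcal K(\cdot,w)\|\lesssim2^{-\beta m}\frac{\omega(K)^{1/2}}{\lambda(\ell(I))}\Big(\frac{\ell(I)}{d_I(w)}\Big)^\kappa,\qquad\beta=\frac{\kappa-s}2\ge2s+3.\tag{3.2}$$

**Proposition 7.** $\displaystyle\sum_{k\ge0}\sum_{K\in\mathscr G_k}\|\Pi_KTH_kf\|^2\lesssim(A+\mathcal T)^2\|f\|^2.$

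*Proof.* **Step 1: reduction to the ancestors of $K$.** For $L\supsetneq K$, put $\chi_{L,K}=1_L-1_{L'}$, where $L'$ is the child of $L$ containing $K$. Telescoping gives
$$H_kf=\phi_K+\sum_{m=0}^{k-1}(1-1_{K^{(m)}})(H_{k-m}-H_{k-m-1})f,$$
where
$$\phi_K=\langle f\rangle_K1_K+\sum_{L\supsetneq K}\langle f\rangle_L\chi_{L,K}.$$
For fixed $m$, by (3.2) and (2.2), the $m$th terms contribute a sum of squares at most
$$C4^{-\beta m}\sum_{j\ge1}\sum_{I\in\mathscr G_j}\omega(I)\,\mathsf P\big(I,(H_j-H_{j-1})f\big)^2\lesssim4^{-\beta m}A^2\|f\|^2.$$
By Minkowski's inequality, it remains to estimate $\sum_K\|\Pi_KT\phi_K\|^2$.

Put $b(L)=\sigma(L)/\lambda(\ell(L))$. Applying (3.2) with $I=K^{(m-1)}$ gives
$$\|\Pi_KT\chi_{L,K}\|\lesssim2^{-\beta m}b(L)\,\omega(K)^{1/2},\qquad L=K^{(m)},\ m\ge1.\tag{3.3}$$

**Step 2: record cubes.** Let $N=2s+2$. Call $R\in\mathscr G$ a *record* if
$$\sigma(R^{(i)})\le2^{Ni}\sigma(R)$$
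for all its ancestors. The cube $I_0$ is a record. Let $\mathcal C(R)$ be the set of cubes for which $R$ is the smallest record containing them. If $K\in\mathcal C(R)$, then every cube between $K$ and $R$ also belongs to $\mathcal C(R)$.

Suppose $L\in\mathcal C(R)$ lies $j$ generations below $R$. Then $R$ is the smallest maximizer of $\sigma(I)\ell(I)^{-N}$ over $I\supseteq L$. Hence $\sigma(L)\le2^{-Nj}\sigma(R)$. Since $\omega(L)\le\omega(R)$ and $\lambda(\ell(L))\gtrsim2^{-sj}\lambda(\ell(R))$, we obtain
$$b(L)^2\omega(L)\lesssim4^{-j}A^2\sigma(L).\tag{3.4}$$

We derive two estimates. First, for a record $R$ and scalars $c_i$,
$$\sum_{K\subseteq R}\Big\|\Pi_KT\sum_{i\ge1}c_i\chi_{R^{(i)},R}\Big\|^2\lesssim A^2\sigma(R)\sum_{i\ge1}2^{-i}|c_i|^2.\tag{3.5}$$
Indeed, $b(R^{(i)})\le2^{Ni}b(R)$ and $\beta\ge N+1$. So if $K$ lies $j$ generations below $R$, (3.3) bounds the corresponding norm by
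$$C2^{-\beta j}b(R)\,\omega(K)^{1/2}\sum_i2^{-i}|c_i|.$$
Square, sum over $K$, and use $b(R)^2\omega(R)\le A^2\sigma(R)$.

Second, for $I\in\mathcal C(R)$ and any function $u$ with $u1_I\in L^2(\sigma)$,
$$\sum_{\substack{K\in\mathcal C(R)\\K\subseteq I}}\Big\|\Pi_KT\sum_{K\subsetneq L\subseteq I}\langle u\rangle_L\chi_{L,K}\Big\|^2
\lesssim\sum_{\substack{L\in\mathcal C(R)\\L\subseteq I}}|\langle u\rangle_L|^2b(L)^2\omega(L)\lesssim A^2\|u1_I\|^2.\tag{3.6}$$
The first inequality follows from (3.3) and Cauchy–Schwarz. The second follows from (3.4), because the sum of $|\langle u\rangle_L|^2\sigma(L)$ over one generation is at most $\|u1_I\|^2$.

**Step 3: four terms.** For a record $R$, put
$$f_R=\sum_k\sum_{I\in\mathcal C(R)\cap\mathscr G_k}1_I(H_{k+1}-H_k)f.$$
Then $\sum_R\|f_R\|^2\le\|f\|^2$. Also $\langle f_R\rangle_I=\langle f\rangle_I-\langle f\rangle_R$ whenever $I\in\mathcal C(R)$ and $\sigma(I)>0$. So for $K\in\mathcal C(R)$ we have, $\sigma$-almost everywhere,
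$$\phi_K=\langle f\rangle_R1_{I_0}+\langle f_R\rangle_K1_K+\sum_{K\subsetneq L\subseteq R}\langle f_R\rangle_L\chi_{L,K}+\sum_{i\ge1}\big(\langle f\rangle_{R^{(i)}}-\langle f\rangle_R\big)\chi_{R^{(i)},R}.$$
We estimate the four contributions in turn.

*First term.* Put $a_R=\sum_{K\in\mathcal C(R)}\|\Pi_KT1_{I_0}\|^2$ for records, and $a_I=0$ for other cubes. For a record $R$, write $1_{I_0}=1_R+\sum_i\chi_{R^{(i)},R}$. Then (3.1), testing and (3.5) give
$$\sum_{I\subseteq R}a_I\lesssim(A+\mathcal T)^2\sigma(R).$$
The same bound holds for every cube, by summing over the maximal records in it. Lemma 6 with $V=\mathbb C$ gives $\sum_Ra_R|\langle f\rangle_R|^2\lesssim(A+\mathcal T)^2\|f\|^2$.

*Second term.* For $K\subseteq I$ in $\mathcal C(R)$, write $1_K=1_I-\sum_{K\subsetneq L\subseteq I}\chi_{L,K}$. Then (3.1), testing and (3.6) with $u=1$ give
$$\sum_{K\in\mathcal C(R),\,K\subseteq I}\|\Pi_KT1_K\|^2\lesssim(A+\mathcal T)^2\sigma(I).$$
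For other cubes $I\subset R$ this sum is empty. Lemma 6 bounds the contribution of $\mathcal C(R)$ by $C(A+\mathcal T)^2\|f_R\|^2$. Sum over $R$.

*Third term.* Apply (3.6) with $I=R$ and $u=f_R$, and sum over $R$.

*Fourth term.* By (3.5), its total contribution is at most
$$CA^2\sum_{i\ge1}2^{-i}\sum_{k\ge i}\|H_kf-H_{k-i}f\|^2\le CA^2\sum_{i\ge1}i2^{-i}\|f\|^2.\qquad∎$$

## 4. From averages to polynomial projections

**Proposition 8.** $\displaystyle\sum_{k\ge0}\sum_{K\in\mathscr G_k}\|\Pi_KTE_kf\|^2\lesssim(A+\mathcal T_V)^2\|f\|^2.$

*Proof.* By Proposition 7, we may replace $E_kf$ by $u_k=E_kf-H_kf$. We first show that
$$\sum_k\sum_{K\in\mathscr G_k}\|\Pi_KT((1-1_K)u_k)\|^2\lesssim A^2\|f\|^2.\tag{4.1}$$

Write $u_k=\sum_{i\ge0}v_{k+i}$, where $v_m=(H_{m+1}-H_m)f-D_mf$. The function $v_m$ is supported on the boxes $Q_I$ with $I\in\mathscr G_m$, and it has mean zero on each of them. Also $\sum_m\|v_m\|^2\le4\|f\|^2$.

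Let $I\in\mathscr G_{k+i}$ be disjoint from $K\in\mathscr G_k$. The values of $d_K$ on $Q_I$ are comparable. The oscillation on $Q_I$ of the $L^2(\omega)$-valued function $w\mapsto\Pi_K\mathcal K(\cdot,w)$ is at most
$$C\frac{\omega(K)^{1/2}}{\lambda(\ell_k)}\min\big\{(\ell_k/d_K)^\kappa,\ 2^{-i}\big\}.$$
The first bound is (3.2) with $m=0$. For the second, the good cubes in $\Pi_K$ are at distance at least $2^{-r/2}\ell_k$ from $I$. So we may use (K2) in the second variable when $i\ge r$, and (K1) when $i<r$.

Take the geometric mean of the two bounds, and use $\kappa/2\ge s+1$ and the vanishing means. This gives
$$\|\Pi_KT((1-1_K)v_{k+i})\|\lesssim2^{-i/2}\omega(K)^{1/2}\,\mathsf P(K,v_{k+i}).$$
Now (2.2) and Minkowski's inequality prove (4.1).

For the remaining part, define Hermitian forms on $V_\sigma$ by
$$a_K(q)=\|\Pi_KT((q-\langle q\rangle_K)1_K)\|^2.$$
If $q_K$ is the projection of $f$ onto $V_\sigma1_K$, then $\|\Pi_KT(1_Ku_k)\|^2=a_K(q_K)$. So it suffices to check the hypothesis of Lemma 6.

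Fix $I\in\mathscr G$ and $q\in V_\sigma$, and apply the preceding estimates to $f=q1_I$. For $K\in\mathscr G_k$ with $K\subseteq I$ we have $E_kf=f$. Hence
$$(q-\langle q\rangle_K)1_K=f-H_kf-(1-1_K)u_k.$$
The three terms are controlled by (3.1) with polynomial testing, by Proposition 7, and by (4.1), respectively. Thus
$$\sum_{K\subseteq I}a_K(q)\lesssim(A+\mathcal T_V)^2\|q1_I\|^2.\qquad∎$$

## 5. Proof of Theorem 3(a)

Let $f,g$ be bounded, with compact support in $X$. Choose $\mathscr G$ and $\mathscr G'$ independently, as follows.

- In (D), cut the circle at a uniformly distributed point $\theta$.
- In (E), take $\ell_0\ge\varepsilon$ so large that both supports lie in $[-\ell_0/8,\ell_0/8]^n$. Use the top cube $\theta+[-\ell_0/2,\ell_0/2)^n$, with $\theta$ uniform in $[-\ell_0/4,\ell_0/4)^n$.

All pairings below converge absolutely. In (E) the kernel is bounded. In (D),
$$\iint|\mathcal K|\,d\sigma\,d\omega\lesssim\sum_k\sum_{I\in\mathscr G_k}\frac{\sigma(3I)\omega(3I)}{\lambda(2^{-k})}\lesssim A^2\sum_k2^k\lambda(2^{-k})<\infty,$$
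because $s_0>1$.

Since $E_mf=f$ and $E'_mg=g$ for large $m$,
$$\langle Tf,g\rangle=\langle TE_0f,E_0'g\rangle+\sum_{m\ge0}\langle TE_{m+1}f,D'_mg\rangle+\sum_{m\ge0}\langle D_mf,T^*E'_mg\rangle.\tag{5.1}$$

**Comparable scales.** Let $\mathcal W(t)$ be the least constant such that
$$\|1_{10I}T(q1_I)\|\le\mathcal W(t)\|q1_I\|\qquad(q\in V_\sigma,\ \ell(I)\le t)$$
and the dual inequality hold. Fix $0<\delta<1/2$. Let $Z_m$ be the set of $z$ for which $x(z)$ is within $\delta\ell_m$ of the boundary of some cube of $\mathscr G_{m+1}$. We claim that if $h=E_{m+1}h$, then
$$\sum_{J\in\mathscr G'_m}|\langle Th,\Delta_Jg\rangle|\le\|h\|\Big(C_\delta(A+\mathcal T_V)\|D'_mg\|+C\mathcal W(\ell_0)\|1_{Z_m}D'_mg\|\Big).\tag{5.2}$$

For each $J$, remove from $h$ the boundedly many polynomial pieces $h1_I$ for which $I\in\mathscr G_{m+1}$ meets $3J$. The rest of $h$ lives where $w\notin Q_{3J}$ or $y(w)>\ell_m/2$. By (K2) and (K1), it contributes at most $C\omega(J)^{1/2}\mathsf P(J,h)\|\Delta_Jg\|$.

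For a removed piece, we have $Q_J\subset Q_{10I}$. We split $Q_J$ into three parts.

- On $Q_I$, testing bounds the norm of $T(h1_I)$ by $\mathcal T_V\|h1_I\|$.
- On $Z_m\setminus Q_I$, the bound is $\mathcal W(\ell_0)\|h1_I\|$.
- Elsewhere, $d(z,w)\ge\delta\ell_m$ for all $w\in Q_I$. So (K1) gives the bound $C_\delta A\|h1_I\|$.

Cauchy–Schwarz, bounded overlap and (2.2) now prove (5.2). The same argument bounds $\langle TE_0f,E'_0g\rangle$, with $E'_0g$ in place of $D'_0g$. No cancellation is needed there, since $Q_{I_0}\subset Q_{3I'_0}$.

**Passing to good cubes.** Fix $\mathscr G'$ and $J\in\mathscr G'_m$ with $m\ge r$ and $\Delta_Jg\ne0$. Then $J\subset I_0$. Condition on the shift $\theta$ of $\mathscr G$ modulo $\ell_m$. This determines $E_{m+1}f$.

For $1\le j\le m$, each coordinate of $\theta$ modulo $\ell_j$ is still uniform on $2^{m-j}$ equally spaced values. So the conditional probability that $J$ fails the goodness condition at generation $j$ is $O(2^{-(m-j)/2})$. This also holds for $j=0$, since $\partial I_0$ is covered by the boundaries of generation 1. Choose $r=r(n)$ so that the sum over $j\le m-r$ is at most $1/2$. Then
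$$\mathbb E\sum_{m\ge r}\sum_{J\in\mathscr G'_m}|\langle TE_{m+1}f,\Delta_Jg\rangle|\le2\,\mathbb E\sum_{m\ge r}\sum_{\substack{J\in\mathscr G'_m\\ J\text{ good}}}|\langle TE_{m+1}f,\Delta_Jg\rangle|.$$

Write $E_{m+1}f=E_{m-r}f+h_m$ for $m\ge r$, and put $h_m=E_{m+1}f$ for $m<r$. By Proposition 8, the terms with $E_{m-r}f$ contribute at most $C(A+\mathcal T_V)\|f\|\|g\|$.

Apply (5.2) to each $h_m$, noting that $\sum_m\|h_m\|^2\lesssim\|f\|^2$. The set $Z_m$ depends only on $\mathscr G$ and contains a given point with probability $O(\delta)$. The function $D'_mg$ depends only on $\mathscr G'$. Hence
$$\mathbb E\sum_m\|1_{Z_m}D'_mg\|^2\lesssim\delta\|g\|^2,$$
and likewise $\mathbb E\|1_{Z_0}E_0'g\|^2\lesssim\delta\|g\|^2$.

The last sum in (5.1) is treated in the same way, with the roles of the two grids exchanged. We obtain
$$|\langle Tf,g\rangle|\le\Big(C_\delta(A+\mathcal T_V)+C\delta^{1/2}\mathcal W(\ell_0)\Big)\|f\|\|g\|.\tag{5.3}$$

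**Removing $\mathcal W$ in (D).** If $w\in Q_I$ and $z\notin Q_I$, then $d(z,w)\gtrsim\rho_a(z)+\rho_a(w)$ for an endpoint $a$ of $I$. Lemma 5 gives $\mathcal W(1)\lesssim\mathcal A+\mathcal T_V$. Take $\delta=1/4$ in (5.3).

**Removing $\mathcal W$ in (E).** Let $t\ge\varepsilon$ and $\ell(I)\le t$. After a translation, (5.3) applies to functions supported in $Q_{10I}$, with $\ell_0=40t$. Thus
$$\mathcal W(t)\le C_\delta(A+\mathcal T_V)+C\delta^{1/2}\mathcal W(40t).$$
By (K1), $\mathcal W(t)\lesssim A(t/\varepsilon)^s$. Choose $\delta$ so that $C\delta^{1/2}\le40^{-s}/2$, and iterate. This gives $\mathcal W(t)\lesssim A+\mathcal T_V$, uniformly in $t$ and $\varepsilon$.

In both cases, (5.3) and density finish the proof. ∎

## 6. Proof of Theorem 3(b)

By symmetry it suffices to treat $T$. Fix a cube $I$ and a nonzero $q\in V_\sigma$. We assume that $q$ is a polynomial in $z$; the argument for $\bar z$ is identical.

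To each complex zero $\zeta$ of $q$ we assign a base point:

- $\zeta$ itself, if $X=\mathbb C$;
- $\operatorname{Re}\zeta$, if $X=\mathbb R$;
- $(\arg\zeta)/2\pi$, if $X=\mathbb D$, with $\arg0=0$.

Let $Z$ consist of these points and the vertices of $I$. The cardinality of $Z$ is bounded in terms of $\kappa$.

Let $M$ be a large absolute constant. Let $W$ range over the maximal dyadic subcubes of $I$ with $\operatorname{dist}(W,Z)\ge M\ell(W)$. They partition $I\setminus Z$, and $\operatorname{dist}(W,Z)\asymp\ell(W)$ by maximality. Choose cubes $\widetilde W$ of side $3\ell(W)$ with
$$3W\cap I\subset\widetilde W\subset I.$$
These have bounded overlap, because $\operatorname{dist}(x,Z)\asymp\ell(W)$ on $\widetilde W$.

Let $z,w\in Q_{\widetilde W}$. Then $|z-w|\lesssim d(z,w)\lesssim\ell(W)$, while every zero $\zeta$ has distance $\gtrsim\ell(W)$ from $Q_{\widetilde W}$. Factoring $q$ gives
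$$|q(z)|\asymp|q(w)|,\qquad|q(z)-q(w)|\lesssim\frac{d(z,w)}{\ell(W)}|q(w)|.$$
Therefore, on $Q_W$,
$$|T(q1_{\widetilde W})|\lesssim|q|\,|T1_{\widetilde W}|+\sum_{m\ge0}2^{-m}S_{C2^{-m}\ell(W)}(q1_{\widetilde W}).$$
Indicator testing, Lemma 4 and bounded overlap give
$$\sum_W\|1_WT(q1_{\widetilde W})\|^2\lesssim(A+\mathcal T)^2\|q1_I\|^2.$$

It remains to treat the pairs $(z,w)\in Q_I\times Q_I$ that lie in no $Q_W\times Q_{\widetilde W}$. For such a pair, one of the following holds:

- $x(z)\in Z$;
- $x(z)\in W$ and $y(z)>\ell(W)$;
- $z\in Q_W$ and $w\notin Q_{\widetilde W}$.

In each case $d(z,w)\gtrsim\operatorname{dist}(x(z),Z)$. So $d(z,w)\gtrsim\rho_a(z)+\rho_a(w)$, where $a$ is a point of $Z$ nearest to $x(z)$. On these pairs,
$$|\mathcal K(z,w)|\lesssim\sum_{a\in Z}\frac1{\lambda(\rho_a(z)+\rho_a(w))}.$$
By Lemma 5, they contribute at most $C\mathcal A\|q1_I\|$ to $\|1_IT(q1_I)\|$. ∎

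## 7. Proofs of Theorems 1 and 2

When $d_I(w)\le C\ell(I)$, condition (K2) follows from (K1). So it only needs checking when $d_I(w)/\ell(I)$ is large. There it follows from Taylor's theorem on the convex hull of $Q_I$, given the derivative bounds below.

**Proof of Theorem 1.** For (b), extend $\lambda$ by $\lambda(t)=t^2\lambda(1)$ for $t>1$. The class $\mathcal D$ is characterized by upper and lower power bounds on the ratios of the tails $\int_{1-t}^1\nu$ [5, Section 2]. These give the required bounds on $\lambda$, with $s_0>1$.

Pennanen, Rättyä, Wang and Wu [16, Theorem 1 and the remark following it] proved that
$$|\partial_z^j\mathcal K(z,w)|\lesssim\frac1{|1-z\bar w|^j\,\lambda(|1-z\bar w|)},\qquad j\ge0.$$
The kernel is holomorphic in $z$ and Hermitian. So (K1) and (K2) hold with $V_\sigma=V_\omega=\operatorname{span}\{1,z,\dots,z^{\kappa-1}\}$, and Theorem 3 gives (b).

For (a), the same derivative bounds are immediate with $\lambda(t)=t^s$. If $I$ has centre $c$ and $a=(1-\ell(I))e^{2\pi ic}$, then $|1-\bar aw|\asymp d_I(w)$. Hence $\mathcal A\asymp\mathcal B$, and $\mathcal N\lesssim\mathcal B+\mathcal T$.

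The necessity of $\mathcal B$ follows from the familiar rank-one argument (compare [19]). Let $\varphi_a(z)=(a-z)/(1-\bar az)$. Write $(1-t)^s=\sum_jc_jt^j$, so that $\sum_j|c_j|<\infty$. Then
$$\frac{(1-|a|^2)^s}{(1-\bar az)^s(1-a\bar w)^s}=\sum_jc_j\,\varphi_a(z)^j\,\mathcal K(z,w)\,\overline{\varphi_a(w)}^{\,j}.$$
The right side defines an operator of norm at most $\mathcal N\sum_j|c_j|$. The left side has rank one, and the supremum of its norms over $a$ is $\mathcal B$. ∎

**Proof of Theorem 2.** Apply Theorem 3 in case (E) to $\mathcal K1_{|z-w|\ge\varepsilon}$, with $\lambda(t)=t^s$. Condition (K1) is clear. A nonempty box has $\ell(I)\ge\varepsilon$, so the truncation has no effect on $Q_I$ when $d_I(w)/\ell(I)$ is large. Thus (1.1) gives (K2), uniformly in $\varepsilon$. The constants (2.1) are at most those of the introduction.

For (a) and (b), let both spaces consist of all polynomials of degree less than $\kappa$. For (c), use polynomials in $z$ for $V_\omega$ and polynomials in $\bar z$ for $V_\sigma$. This proves all the upper bounds.

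For the lower bounds, note that the diagonal is $\sigma\times\omega$-null, since there is no common atom. Let $I$ have centre $c$ and side $\ell$.

For the Riesz kernels,
$$\sum_j\big((z_j-c_j)-(w_j-c_j)\big)\mathcal K_j(z,w)=|z-w|^{1-s}\gtrsim\ell^{1-s}\qquad(z,w\in I,\ z\ne w).$$
Integrate over the pairs in $I\times I$ with $|z-w|\ge\varepsilon$, and let $\varepsilon\to0$. This gives $\ell^{1-s}\sigma(I)\omega(I)\lesssim\ell\,\mathcal N\sqrt{\sigma(I)\omega(I)}$. Hence $A\lesssim\mathcal N$.

For $(z-w)^{-s}$ with $s=1,2$, put $\rho(z)=\ell+|z-c|$. Multiply the truncated kernel by
$$\Big(\frac{z-c}{\rho(z)}\cdot\frac\ell{\rho(w)}-\frac\ell{\rho(z)}\cdot\frac{w-c}{\rho(w)}\Big)^s.$$
This is a sum of $2^s$ products $u(z)v(w)$ with $|u|,|v|\le1$. So the positive kernel $\ell^s\rho(z)^{-s}\rho(w)^{-s}1_{|z-w|\ge\varepsilon}$ defines an operator of norm at most $2^s\mathcal N$. Letting $\varepsilon\to0$ gives $\mathcal A\lesssim\mathcal N$. ∎

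## References

1. A. Aleman, S. Pott, M. C. Reguera, *Sarason conjecture on the Bergman space*, IMRN (2017); arXiv:1304.1750.
2. M. Alexis, E. Sawyer, I. Uriarte-Tuero, *A T1 theorem for general smooth Calderón–Zygmund operators with doubling weights, and optimal cancellation conditions, II*, J. Funct. Anal. 285 (2023); arXiv:2111.06277.
3. D. Békollé, A. Bonami, *Inégalités à poids pour le noyau de Bergman*, C. R. Acad. Sci. Paris 286 (1978).
4. A. Culiuc, S. Treil, *The Carleson embedding theorem with matrix weights*, IMRN (2019).
5. Y. Duan, K. Guo, J. Hong, F. Yan, *Toeplitz and Hankel operators on Bergman spaces with doubling weights*, arXiv:2609.23402.
6. X. Fang, Z. Wang, *Two weight inequalities for the Bergman projection with doubling measures*, Taiwanese J. Math. 19 (2015).
7. T. Hytönen, *The sharp weighted bound for general Calderón–Zygmund operators*, Ann. of Math. 175 (2012).
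8. T. Hytönen, *The two-weight inequality for the Hilbert transform with general measures*, Proc. London Math. Soc. 117 (2018).
9. T. Hytönen, K. Li, E. Sawyer, *Restricted testing for positive operators*, J. Geom. Anal. 31 (2021).
10. M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero (Part I) and M. Lacey (Part II), *Two-weight inequality for the Hilbert transform: a real variable characterization*, Duke Math. J. 163 (2014).
11. M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero, B. Wick, *Two weight inequalities for the Cauchy transform from $\mathbb R$ to $\mathbb C_+$*, arXiv:1310.4820.
12. J. Li, C.-Y. Shen, E. Sawyer, B. Wick, *Two-weight T1 theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve*, arXiv:2610.16123.
13. B. Muckenhoupt, *Hardy's inequality with weights*, Studia Math. 44 (1972).
14. F. Nazarov, S. Treil, A. Volberg, *Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures*, arXiv:1003.1596.
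15. J. Á. Peláez, J. Rättyä, *Two weight inequality for Bergman projection*, J. Math. Pures Appl. 105 (2016).
16. A. Pennanen, J. Rättyä, S. Wang, F. Wu, *Optimal off-diagonal upper estimates for Bergman reproducing kernels*, arXiv:2607.19959.
17. R. Rahm, E. Sawyer, B. Wick, *Weighted Alpert wavelets*, J. Fourier Anal. Appl. 27 (2021).
18. E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero, *A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition*, Rev. Mat. Iberoam. 32 (2016).
19. K. Stroethoff, D. Zheng, *Products of Hankel and Toeplitz operators on the Bergman space*, J. Funct. Anal. 169 (1999).
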